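\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{namedtheorem}{\theoremname}
\newcommand{\theoremname}{}
\newenvironment{named}[1]{\renewcommand{\theoremname}{#1}\begin{namedtheorem}}{\end{namedtheorem}}
\numberwithin{equation}{subsection}

\DeclareMathOperator{\Sub}{Sub}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\arcsinh}{arcsinh}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\TT}{\mathcal T}
\newcommand{\CC}{\mathcal C}
\newcommand{\Rel}{\mathcal R}

\title{On limits of lattices: random subgroups and grafting}
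\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
An invariant random subgroup of a Lie group is co-sofic if it is a limit of random subgroups supported on lattices. Gelander asked whether this always happens, in particular for $\SL_2(\RR)$. We show that the answer is no in every simple Lie group of real rank one. For torsion-free subgroups of $\PSL_2(\RR)$, we determine how the answer depends on the topology of the quotient surface. Every unimodular random hyperbolic surface of infinite area that is planar or two-ended is a Benjamini--Schramm limit of closed hyperbolic surfaces, while each of the four remaining topological types carries an example that is not co-sofic. The positive results use conformal grafting to put an invariant ideal triangulation on a small perturbation of any random surface. The negative results use the failure of the Aldous--Lyons conjecture.
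\end{abstract}

\section{Introduction}

The closed subgroups of a second countable, locally compact group $G$ are the points of a compact metrizable space $\Sub(G)$. In its \emph{Chabauty topology}, $H_n\to H$ when $H$ is both the set of limits and the set of accumulation points of sequences $h_n\in H_n$. A conjugation invariant Borel probability measure on $\Sub(G)$ is an \emph{invariant random subgroup}, or IRS; see \cite{AGV,7s}, and \cite{Gel1,Gel2} for surveys. A lattice $\Lambda<G$ gives an IRS $\mu_\Lambda$, the law of $g^{-1}\Lambda g$ for a uniformly random coset $\Lambda g$. For simple Lie groups, weak$^*$ convergence of these measures is Benjamini--Schramm convergence of the locally symmetric quotients. An IRS is \emph{co-sofic} if it lies in the closed convex hull of the $\mu_\Lambda$.

Gelander \cite{Gel1,Gel2} asked whether every IRS of a given group is co-sofic, and drew attention to the case of $\SL_2(\RR)$. For free groups this is the Aldous--Lyons conjecture \cite{AL}, which was disproved by Bowen--Chapman--Lubotzky--Vidick \cite{BCLV} and Bowen--Chapman--Vidick \cite{BCV}. For discrete IRSs of simple Lie groups of higher rank, the answer is yes, by the Stuck--Zimmer theorem \cite{SZ,7s}. Groups of rank one have many more IRSs, see e.g.\ \cite{7sII,Rai}, and to our knowledge the question has remained open for all of them.

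\subsection{Limits of closed hyperbolic surfaces}

By a \emph{random surface} we mean an IRS of $\PSL_2(\RR)$ concentrated on discrete, torsion-free groups $\Gamma$, which we view through the quotient $X=\Gamma\backslash\HH^2$. Biringer--Raimbault \cite{BR} showed that if $X$ has infinite area, then it almost surely has one of eleven topological types. Five of these are planar. Three have infinite genus, with one end, two ends or a Cantor set of ends, all accumulated by genus. They are called the \emph{Loch Ness monster}, the \emph{ladder} and the \emph{blooming Cantor tree}. The last three are \emph{punctured versions} of these, obtained by deleting a closed discrete set that accumulates at every end. We decide the question for each type.

\begin{named}{Theorem \ref{thm:closed}}[Informal version]
A random surface of infinite area that is planar, or that has exactly two ends other than cusps, is a limit of closed hyperbolic surfaces.
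\end{named}

\begin{named}{Theorem \ref{thm:four}}[Informal version]
The Loch Ness monster, the blooming Cantor tree and their punctured versions each occur as the topological type of an ergodic random surface that is not co-sofic.
\end{named}

The tool that starts the proof of Theorem \ref{thm:closed} comes from Biringer--Lazarovich--Leitner \cite{BLL}. In order to study the topology of $\Sub(\PSL_2(\RR))$, they deform a surface by inserting Euclidean cylinders and then uniformizing. They prove that this \emph{conformal grafting} is Chabauty continuous, even in infinite type, and even if extra cylinders are inserted far from the base point. This suggests that grafting at a sparse, invariantly chosen set of places should barely change an IRS.

We graft half-infinite cylinders along small circles, rather than along geodesics. The lower bound on distances, which is the hard step in \cite{BLL}, then follows from the Schwarz lemma. On the other hand, we must control area, since the base point has to be resampled. The result holds for every topological type.

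\begin{named}{Propositions \ref{prop:graft} and \ref{prop:triang}}[Informal version]
Every random surface of infinite area is a limit of graftings of itself that carry invariant ideal triangulations.
\end{named}

Ideal triangles can be glued with arbitrary shears. So a finite graph that approximates the dual graph of the triangulation gives an honest hyperbolic surface, and the problem becomes combinatorial.

The closest earlier results concern graphs. Angel--Hutchcroft--Nachmias--Ray \cite{AHNR} approximated simply connected unimodular maps by finite ones. This was extended in various directions by Tim\'ar \cite{Tim}, Conley--Gaboriau--Marks--Tucker-Drob \cite{CGMT} and Jard\'on-S\'anchez \cite{JS}. We use their idea of dualizing a one-ended forest. For surfaces with many ends we combine it with a cutting argument in the spirit of Maskit's planarity theorem \cite{Mas}, which plays the role of the tree decompositions in \cite{JS}. We do not treat quotients with cone points.

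\subsection{Simple Lie groups}

The obstruction behind Theorem \ref{thm:four} is not special to dimension two.

\begin{named}{Theorem \ref{thm:rankone}}[Informal version]
Every discrete IRS of a noncompact simple Lie group $G$ is co-sofic if and only if $G$ has real rank at least two. In rank one, the co-sofic IRSs are nowhere dense.
\end{named}

It is natural to move the counterexample of \cite{BCLV,BCV} into a lattice $\Gamma<G$ and then induce to $G$. There are two difficulties. First, the lattices approximating the induced IRS need not be related to $\Gamma$. We show that they still carry finite approximate actions of $\Gamma$, as long as the random subgroup contains a fixed nontrivial normal subgroup of $\Gamma$. This is related to Carderi's work on cross sections of limits of lattices \cite{Car}.

Second, $\Gamma$ may have property (T), and hence no free quotients. Here we use the wreath-like quotients of Chifan--Ioana--Osin--Sun \cite{CIOS}. We choose subgroups independently in each coordinate, much as one does in lamplighter groups \cite{BGK}.

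\subsection{Outline}

Section \ref{sec:background} collects background. Grafting and triangulations are treated in \S\ref{sec:graft}, and \S\ref{sec:closing} contains the proof of Theorem \ref{thm:closed}. In \S\ref{sec:negative} we prove Theorems \ref{thm:four} and \ref{thm:rankone}.

\section{Background}\label{sec:background}

\subsection{Vectored surfaces and mass transport}

Fix a unit tangent vector to $\HH^2$. Discrete torsion-free subgroups of $\PSL_2(\RR)$ then correspond to complete oriented hyperbolic surfaces $X$ equipped with a unit vector $v$. We write $o$ for the base point of $v$. By \cite{AB}, a probability measure on such pairs is an IRS exactly when the direction of $v$ is uniform given $(X,o)$ and the \emph{mass transport principle} holds:
$$\EE\int_X\Phi(X,o,x)\,dx=\EE\int_X\Phi(X,x,o)\,dx\qquad\text{for all Borel }\Phi\geq0.$$
We think of $\Phi(X,x,y)$ as the mass sent from $x$ to $y$. The principle remains true when $X$ carries extra invariant random structure, such as a Poisson process. See \cite{GLLN} for recent work on the topology and dynamics of these random manifolds.

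We will use the following special case of a convergence criterion from \cite[\S3.4]{BLL}.

\begin{lemma}[Convergence via conformal maps]\label{lem:conv}
Suppose that $r_n\to\infty$ and that $\psi_n:B_X(o,r_n)\to X_n$ are conformal embeddings with $d\psi_n^{-1}(v_n)\to v$. If the image of $\psi_n$ contains a ball around the base point of $v_n$ whose radius tends to infinity, then $(X_n,v_n)\to(X,v)$ in the Chabauty topology.
\end{lemma}

The next lemma is standard, compare \cite{7sII}.

\begin{lemma}[Invariant convex sets]\label{lem:convex}
Let $W\subset\HH^2$ be a random nonempty convex set, open or closed, whose law is $\PSL_2(\RR)$-invariant. Then $W=\HH^2$ almost surely.
\end{lemma}

\begin{proof}
Let $x_t$ be a unit speed geodesic ray from a fixed point $x_0$, in an independent uniform direction. The law of $d(x_t,W)$ does not depend on $t$. If $W\neq\HH^2$ with positive probability, then with positive probability the ray enters a half-plane missed by $W$ and $d(x_t,W)\to\infty$. This is a contradiction.
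\end{proof}

Applying this to the convex hull of the limit set, we see that a random surface has no flares. So the deleted points in the punctured types above are cusps. We write $\bar X$ for $X$ with its cusps filled in.

Finally, we recall the collar lemma \cite{Bus}. A simple closed geodesic of length $\ell$ has an embedded collar of width $w(\ell)=\arcsinh(1/\sinh(\ell/2))$ on each side, and each half has area $\ell/\sinh(\ell/2)$. A cusp has an embedded horoball collar of area $2$. The collars of cusps and of disjoint simple closed geodesics are pairwise disjoint.

\subsection{Treeable equivalence relations}

A countable Borel equivalence relation is \emph{treeable} if its classes are the components of an acyclic Borel graph. In the presence of an invariant measure we ignore null sets. We need three known facts.

\begin{enumerate}
\item[(E1)] The restriction of a treeable relation to a Borel set is treeable \cite{JKL}. If every component of a locally finite Borel graph has two ends, its connectivity relation is hyperfinite \cite{Mil}, and so treeable.
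\item[(E2)] A locally finite, measure preserving Borel graph on a finite measure space, all of whose components are infinite and one-ended, has almost everywhere a Borel spanning subforest whose components are one-ended trees \cite{CGMT}.
\item[(E3)] Let $\Rel$ be a treeable, probability measure preserving relation. Let $D$ be a bounded degree Borel multigraph whose edges join $\Rel$-related points, with real-valued Borel marks on its half-edges. Then the component of a random point is a local weak limit of uniformly rooted finite marked graphs. This is the theorem of Elek--Lippner \cite{EL} that treeable relations are sofic; real marks are reduced to finite-valued ones by rounding.
\end{enumerate}

\section{Grafting}\label{sec:graft}

Throughout this section, $\mu$ is a random surface for which $X$ almost surely has infinite area.

\subsection{Grafting along a sparse net}

Call the set where the injectivity radius exceeds $1/2$ the \emph{thick part} of $X$. It is nonempty. The components of its complement form a locally finite family of compact annuli, circles and cusp neighborhoods.

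Fix $R\geq2$ and let $\Pi_1,\Pi_2,\ldots$ be independent Poisson processes of unit intensity on the thick part. We build a set $P=P_R$ in stages. At stage $j$, add each point of $\Pi_j$ that is farther than $R$ from all previously chosen points and from all other points of $\Pi_j$. Distinct points of $P$ are then more than $R$ apart.

Almost surely, every thick point is within distance $R$ of $P$. Indeed, fix a small ball in the thick part. At some stage $\Pi_j$ has exactly one point in the $R$-neighborhood of this ball, and that point lies in the ball. It is either added to $P$ or is already within $R$ of $P$.

Now remove a small round disc about each point of $P$ and graft a half-infinite Euclidean cylinder onto the boundary circle. The result is conformally equivalent to $X\setminus P$. Let $X_R$ be this surface with its complete hyperbolic metric, and write that metric as $\lambda$ times the metric of $X$. Note that $\bar X_R=\bar X$.

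The preimage $\tilde P\subset\HH^2$ is $1$-separated, and the metric of $X_R$ lifts to the Poincar\'e metric of $\HH^2\setminus\tilde P$. Comparing this domain with $\HH^2$, and with discs contained in it, the Schwarz lemma gives
\begin{equation}\label{eq:schwarz}
1\leq\lambda(x)\leq\coth\big(d(x,P)/2\big).
\end{equation}
Here $d$ is the distance in $X$. We can also compare with the punctured disc of radius $1$ about a point of $\tilde P$. This gives universal constants $A_0,\epsilon>0$ such that for every $p\in P$,
\begin{equation}\label{eq:puncture}
\int_{B(p,1/2)}\lambda^2\leq A_0,\qquad B(p,\epsilon)\setminus\{p\}\ \text{ lies in the collar of the cusp $p$ of }X_R.
\end{equation}
For the second assertion, note that the circles about $p$ of radius at most $\epsilon$ are uniformly short in $X_R$, and a short enough loop around a cusp lies in its collar.

Let $\mu_R$ be the law of $(X_R,v/\lambda(o))$, after biasing the underlying probability measure by $\lambda(o)^2/\EE\lambda(o)^2$.

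\begin{proposition}[Continuity of sparse grafting]\label{prop:graft}
Each $\mu_R$ is an IRS, and $\mu_R\to\mu$ as $R\to\infty$.
\end{proposition}

\begin{proof}
Let $V(r)$ be the area of a ball of radius $r$ in $\HH^2$. We first show that for fixed $r$,
\begin{equation}\label{eq:sparse}
\PP\big(d(o,P)\leq r\big)\to0\quad\text{as }R\to\infty.
\end{equation}
Fix $A>0$ and suppose $R>4r$. Let each point $x$ with $d(x,P)\leq r$ and $\area B(x,R/4)\geq A$ spread unit mass evenly over $B(x,R/4)$. All points that send mass to $o$ are within $r$ of a single point of $P$, so $o$ receives at most $V(r)/A$. Hence
$$\PP\big(d(o,P)\leq r\big)\leq V(r)/A+\PP\big(\area B(o,R/4)<A\big).$$
The last term tends to zero since $X$ has infinite area. As $A$ is arbitrary, \eqref{eq:sparse} follows.

Next, for $p\in P$ let each $x\in B(p,1/2)$ spread mass $\lambda(x)^2$ evenly over that ball. By \eqref{eq:puncture},
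$$\EE\big[\lambda(o)^2\,;\ d(o,P)<1/2\big]\leq\frac{A_0}{V(1/2)}\,\PP\big(d(o,P)<1/2\big).$$
Together with \eqref{eq:schwarz} and \eqref{eq:sparse}, this shows that $\EE\lambda(o)^2$ is finite and tends to $1$. Since $\lambda\geq1$, the effect of the biasing tends to zero in total variation.

The mass transport principle for $\mu_R$ and a function $\Phi$ is the principle for $(X,P)$ applied to $\lambda(x)^2\lambda(y)^2\Phi(X_R,x,y)$. So $\mu_R$ is an IRS.

Finally, let $r=d(o,P)$. The inclusion $B_X(o,r)\to X_R$ is conformal. Since $\lambda\geq1$, its image contains the $r$-ball about $o$ in $X_R$. By \eqref{eq:sparse} and \eqref{eq:schwarz}, $r\to\infty$ and $\lambda(o)\to1$ in probability. Lemma \ref{lem:conv} then shows that $(X_R,v/\lambda(o))\to(X,v)$ in probability.
\end{proof}

\subsection{Ideal triangulations}

A \emph{triangulated random surface} is a random pair $(\Gamma,\TT)$ with $\PSL_2(\RR)$-invariant law, where $\Gamma$ is discrete and torsion-free and $\TT$ is a $\Gamma$-invariant, locally finite tiling of $\HH^2$ by ideal triangles. We require the vertices of $\TT$ to be exactly the parabolic fixed points of $\Gamma$, and each cusp of the quotient to meet finitely many triangles.

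\begin{proposition}[Triangulating the grafted surface]\label{prop:triang}
Each $\mu_R$ is the law of $\Gamma$ for some triangulated random surface $(\Gamma,\TT)$.
\end{proposition}

\begin{proof}
We adapt the construction of Bowditch--Epstein \cite{BE}. Distances are now measured in $X_R$. Let $\mathcal B\subset X_R$ be the union of the cusp collars.

We claim that there is no ray along which the distance to $\mathcal B$ tends to infinity. By \eqref{eq:schwarz} and \eqref{eq:puncture}, every point of the thick part of $X$ is within $R\coth(\epsilon/2)$ of $\mathcal B$. So such a ray would eventually stay in one component of the complement of the thick part. But each component is compact after $\mathcal B$ is removed from it, which proves the claim.

Write $X_R=\Gamma\backslash\HH^2$ and lift $\mathcal B$ to disjoint horoballs $B_\xi$, indexed by the parabolic fixed points. Only finitely many of these meet a given compact set. Let $V_\xi$ be the Voronoi cell of $B_\xi$. It is closed and convex, and it contains the ray to $\xi$ from each of its points. If $V_\xi$ had points arbitrarily far from $B_\xi$, then since $\partial B_\xi$ is compact modulo the stabilizer of $\xi$, the cell would contain a whole ray leaving $B_\xi$ orthogonally. This contradicts the claim. Hence $\partial V_\xi$ is a polygonal line with compact edges, finite in number modulo the stabilizer. The union of these lines is a locally finite graph onto which $\HH^2$ deformation retracts, so it is a tree.

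To each vertex of the tree, associate the ideal polygon spanned by the centers of the adjacent cells. Its sides correspond to the edges at that vertex. The two polygons at the ends of an edge lie on opposite sides of their common side. To see this, put the center $\xi$ of one adjacent cell at $\infty$ in the upper half-plane. The edges of $\partial V_\xi$ are then arcs of semicircles whose centers occur in increasing order, and these are the centers of the neighboring cells.

It follows that the polygons tile an increasing union $W$ of ideal polygons, and that $W$ is open and convex. By Lemma \ref{lem:convex}, $W=\HH^2$ almost surely. To finish, cut each polygon of the quotient into triangles by the diagonals from an independent, uniformly chosen corner.
\end{proof}

\section{Closing up}\label{sec:closing}

\subsection{From treeings to closed surfaces}

Let $(\Gamma,\TT)$ be a triangulated random surface, possibly with further invariant decorations. Give the triangles of the quotient independent uniform labels in $[0,1]$, and number the sides of each triangle $1,2,3$ counterclockwise from an independent uniformly chosen side. Let $D$ be the dual graph. We mark each half-edge with its number and with the shear across the corresponding side, and we root $D$ at the triangle containing $o$.

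The labels destroy all symmetries. So moving the root defines a countable Borel equivalence relation $\Rel$ whose classes are the sets of triangles. All triangles have area $\pi$. Mass transport therefore shows that $\Rel$ is measure preserving, and that given the rooted marked graph, $v$ is uniformly distributed over the root triangle.

\begin{proposition}[Closing up]\label{prop:close}
If $\Gamma$ almost surely has infinite covolume and $\Rel$ is treeable, then the law of $\Gamma$ is a limit of measures $\mu_{\Lambda_n}$, where each $\Lambda_n\backslash\HH^2$ is a closed surface.
\end{proposition}

\begin{proof}
By (E3), $D$ is a local weak limit of finite marked graphs $D_n$. We make three adjustments, none of which affects the limit.

First, delete the vanishing proportion of vertices that do not have exactly three half-edges numbered $1,2,3$, after rounding these numbers. Take two copies of what remains and join each loose half-edge to its twin, with shear zero. On every other edge, average the shears recorded on its two halves.

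Second, since $D$ is infinite, $D_n$ has $o(|D_n|)$ components. Each is a finite cubic graph, so has a nonseparating edge. Cut one such edge in each component, and rejoin the half-edges cyclically with shear zero. This makes $D_n$ connected.

Third, glue ideal triangles as prescribed by $D_n$, and perturb the shears by at most $1/n$ so that their sum around every ideal vertex is nonzero. The metric completion is then a compact oriented hyperbolic surface with nonempty geodesic boundary \cite[\S3.4]{Thu}.

Take two copies of this surface with the same orientation, and glue each boundary circle to its twin by an isometry that reverses the boundary orientation. We get a closed, connected, oriented surface $\Lambda_n\backslash\HH^2$. A uniform unit vector on it is obtained by choosing a uniform triangle and then a uniform vector in that triangle.

By the Skorokhod representation theorem, it now suffices to prove the following. Suppose the rooted marked graphs $D_n$ converge to $D$, and normalize all groups so that the root lifts to a fixed triangle $\Delta$ with numbered sides. Then $\Lambda_n\to\Gamma$.

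For a nonbacktracking path $w$ from the root of $D$, let $\Delta_w$ be the triangle of $\TT$ reached by developing along $w$. Define $\Delta_{w,n}$ similarly using $D_n$, where paths are matched using the side numbers. Then $\Delta_{w,n}\to\Delta_w$. For large $n$, the path $w$ is closed in $D_n$ exactly when it is closed in $D$, and in that case the holonomies satisfy $\gamma_{w,n}\to\gamma_w$. So every element of $\Gamma$ is a limit of elements of $\Lambda_n$.

Conversely, let $K\subset\HH^2$ be compact. For some $k$, it lies in the interior of the ideal polygon $\bigcup_{|w|\leq k}\Delta_w$. So $K\subset\bigcup_{|w|\leq k}\Delta_{w,n}$ for large $n$. An element of $\Lambda_n$ that moves the center of $\Delta$ into $K$ must carry $\Delta$ onto one of these triangles, and hence is $\gamma_{w,n}$ for a closed path with $|w|\leq k$. Thus all accumulation points lie in $\Gamma$.
\end{proof}

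\subsection{Planar surfaces}

For a discrete torsion-free group $\Gamma$ and $\ell\geq0$, let $\Gamma_\ell$ be the normal subgroup generated by the parabolic elements and the elements of translation length at most $\ell$. For $\ell<0$ set $\Gamma_\ell=\Gamma_0$. A closed geodesic is a product of conjugates of simple loops that are no longer than it. So $\Gamma_\ell$ is normally generated by the parabolics and the \emph{simple} closed geodesics of length at most $\ell$.

\begin{lemma}[Disjoint generators]\label{lem:disjoint}
Suppose that $X=\Gamma\backslash\HH^2$ is planar and $L>0$. There is a canonical family $\CC$ of pairwise disjoint simple closed geodesics of length at most $L$ that, together with the parabolics, normally generates $\Gamma_L$ in $\Gamma$.
\end{lemma}

\begin{proof}
We first find $\eta=\eta(L)>0$ such that whenever two simple closed geodesics $\alpha,\beta$ of length at most $L$ cross, either $\alpha\in\Gamma_{|\alpha|-\eta}$ or $\beta\in\Gamma_{|\beta|-\eta}$.

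Set $w_0=w(L)$. At a crossing of angle $\theta$, the geodesic $\alpha$ traverses the $w_0$-neighborhood of $\beta$ in a segment of length $2t\leq L$, where $\sinh t\,\sin\theta=\sinh w_0$. So $\sin\theta$ is bounded below in terms of $L$.

Since $X$ is planar, the curves meet in two distinct points $x,y$. Let $a$ be the shorter arc of $\alpha$ from $x$ to $y$, and let $b,b'$ be the two arcs of $\beta$ from $x$ to $y$, with $|b|\leq|b'|$. By symmetry, assume $|a|\leq|b|$. The arc $a$ must leave the collar of $\beta$, so all three arcs have length at least $w_0$. Now $\beta$ is the product of the loops $b\bar a$ and $a\bar b'$. Each has length at most $|\beta|$ and has a corner at $x$ with angle bounded away from $\pi$. Cutting across that corner shortens the loop by at least some $\eta(L)>0$. Hence $\beta\in\Gamma_{|\beta|-\eta}$.

Let $\CC$ consist of all simple closed geodesics $\gamma$ with $|\gamma|\leq L$ and $\gamma\notin\Gamma_{|\gamma|-\eta}$. We have just shown that these are disjoint. By induction on $\lfloor|\gamma|/\eta\rfloor$, every simple closed geodesic $\gamma$ of length at most $L$ lies in the normal closure of $\CC$ and the parabolics.
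\end{proof}

\begin{proposition}[Treeing a cover]\label{prop:tree}
Let $(\Gamma,\TT)$ be a triangulated random surface that is almost surely planar. Then $(\Gamma_L,\TT)$, decorated with the lifts of $\CC$, is a triangulated random surface whose relation $\Rel$ is treeable.
\end{proposition}

\begin{proof}
The constructions commute with conjugation, and $\Gamma_L$ contains all parabolics of $\Gamma$. So $(\Gamma_L,\TT)$ is a triangulated random surface. Write $X'=\Gamma_L\backslash\HH^2$, and let $\CC'$ be the family of lifts of $\CC$ to $X'$. Each lift is a closed geodesic of length at most $L$.

Attaching discs to $\bar X$ along $\CC$ gives a complex with fundamental group $\Gamma/\Gamma_L$, by Lemma \ref{lem:disjoint}. Its universal cover is $\bar X'$ with discs attached along $\CC'$. Collapse each of these discs to a point. We obtain a simply connected union of surfaces $Q$ glued at isolated points, one for each component of $\bar X'\setminus\CC'$. By Van Kampen's theorem, each $Q$ is a sphere or a plane, and the adjacency graph of the components is a tree.

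The curves of $\CC'$ have disjoint collars of width at least $w(L)$ and avoid the cusp collars. So they cut each ideal triangle into finitely many polygons. These polygons are the faces of locally finite cell decompositions of the surfaces $Q$. The vertices are the cusps and the collapsed sides of curves of $\CC'$, and the edges are subarcs of sides of triangles.

Consider the space of decorated surfaces with one such vertex distinguished, and the measure on it given by mass transport. This measure is finite, because each vertex has its own cusp collar or half collar, with area bounded below in terms of $L$. The $1$-skeleta form a locally finite, measure preserving Borel graph on this space. When $Q$ is a plane its $1$-skeleton is one-ended, so (E2) gives a spanning forest $\mathcal F_Q$ with one-ended components. When $Q$ is a sphere, let $\mathcal F_Q$ be a spanning tree. Here and below, choices from finite sets are made using the labels.

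Join two faces of $Q$ across each edge not in $\mathcal F_Q$. We claim that this gives a spanning tree on the faces. A cycle would separate the vertices of $Q$ into two nonempty sets, at least one finite, with no edge of $\mathcal F_Q$ between them. That is impossible. If there were more than one component, the edges bounding one of them would form a nonempty subgraph of $\mathcal F_Q$ with all degrees even. Such a subgraph contains a cycle or a bi-infinite path, and $\mathcal F_Q$ contains neither.

Finally, join one pair of adjacent polygons across each curve of $\CC'$. Since the adjacency graph of the components is a tree, we get a Borel spanning tree on the set of all polygons. Choosing one polygon in each triangle exhibits $\Rel$ as a restriction of this treeable relation, so (E1) applies.
\end{proof}

\subsection{The approximation theorem}

\begin{theorem}\label{thm:closed}
Let $\mu$ be a random surface for which $X$ almost surely has infinite area. Suppose that $X$ is almost surely planar, or that $\bar X$ almost surely has two ends. Then $\mu=\lim\mu_{\Lambda_n}$ for some torsion-free cocompact lattices $\Lambda_n<\PSL_2(\RR)$.
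\end{theorem}

\begin{proof}
The set of such limits is closed, and grafting does not change $\bar X$. So by Propositions \ref{prop:graft} and \ref{prop:triang}, we may assume that $\mu$ comes from a triangulated random surface $(\Gamma,\TT)$.

If $\bar X$ has two ends, then so does $D$, since it is dual to a locally finite triangulation of $\bar X$. Then $\Rel$ is treeable by (E1), and Proposition \ref{prop:close} applies.

If $X$ is planar, Propositions \ref{prop:tree} and \ref{prop:close} show that the law of $\Gamma_L$ is a limit of closed surfaces for every $L$. The groups $\Gamma_L$ increase to the discrete group $\Gamma$, so they converge to it in the Chabauty topology.
\end{proof}

\section{Random subgroups that are not co-sofic}\label{sec:negative}

In this section $G$ is a connected, noncompact simple Lie group with trivial center.

\subsection{Free groups}

Let $F$ be a finitely generated free group. Its co-sofic IRSs are the limits of laws of stabilizers of uniformly random points in finite $F$-sets. We take all actions on the right. Our starting point is the following.

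\begin{theorem}[\cite{BCLV,BCV}]\label{thm:AL}
Some finitely generated free group has an IRS $\theta_0$ that is not co-sofic.
\end{theorem}

We also need a folklore lemma.

\begin{lemma}[Domination]\label{lem:face}
If $\theta,\theta'$ are IRSs of $F$, with $\theta\leq C\theta'$ and $\theta'$ co-sofic, then $\theta$ is co-sofic.
\end{lemma}

\begin{proof}
The density $f=d\theta/d\theta'$ is conjugation invariant. Given $\eta>0$, choose a continuous $h:\Sub(F)\to[0,C]$ with $\|f-h\|_{L^1(\theta')}<\eta$. Take finite $F$-sets $A_n$ whose stabilizer laws converge to $\theta'$, and for $t>0$ set $A_n^t=\{x\in A_n: h(\Stab x)>t\}$. For each free generator $a$ and all large $n$,
\begin{equation}\label{eq:coarea}
\int_0^\infty|A_n^t\,\triangle\,A_n^ta|\,dt=\sum_{x\in A_n}\big|h(\Stab x)-h(\Stab xa)\big|\leq2\eta|A_n|.
\end{equation}
Each generator restricts to a partial bijection of $A_n^t$. Extend these to permutations, and write $\Stab^t$ for stabilizers in the resulting $F$-set. The measure
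$$\theta_n=\frac1{|A_n|}\int_0^\infty\sum_{x\in A_n^t}\delta_{\Stab^tx}\,dt$$
is a multiple of a co-sofic IRS. The groups $\Stab^tx$ and $\Stab x$ contain the same words of length at most $r$, unless the $r$-ball about $x$ in $A_n$ leaves $A_n^t$. By \eqref{eq:coarea}, the exceptions have total weight at most $C_r\eta$, where $C_r$ depends only on $r$ and $F$. So on sets determined by such words, $\theta_n$ is within $C_r\eta+o(1)$ of $h\theta'$, and hence within $(C_r+1)\eta+o(1)$ of $\theta$. Now let $n\to\infty$ and then $\eta\to0$.
\end{proof}

\subsection{Finite actions from approximating lattices}

Let $\Gamma<G$ be a cocompact lattice and let $\theta$ be an IRS of $\Gamma$. The \emph{induced} IRS of $G$ is the law of $g^{-1}Hg$, where $H$ has law $\theta$ and $g$ is independent and uniform in a fundamental domain for $\Gamma\backslash G$. Given a homomorphism $\iota:F\to\Gamma$, write $\iota^*\theta$ for the law of $\iota^{-1}(H)$.

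\begin{proposition}[Recovering the free group action]\label{prop:decode}
Suppose that $\theta$-almost every subgroup contains a fixed nontrivial normal subgroup $S\lhd\Gamma$, and let $\mu$ be the induced IRS. If $t\mu\leq\mu'$ for some $t>0$ and some co-sofic IRS $\mu'$ of $G$, then $\iota^*\theta$ is co-sofic for every $\iota:F\to\Gamma$.
\end{proposition}

The idea is that the frames at which a subgroup looks like a group between $S$ and $\Gamma$ form a discrete set, on which $\Gamma$ acts. A nearby lattice has a finite set of frames at which this is almost true.

\begin{proof}
Fix a Haar measure $m$ and a left invariant Riemannian metric on $G$, and a metric on $\Sub(G)$. Let $Y=\{H:S\leq H\leq\Gamma\}$, a compact subset of $\Sub(G)$. For any closed subgroup $H$, set
$$Z(H)=\{g\in G:\ g^{-1}Hg\in Y\}.$$
This set is invariant under left multiplication by $H$ and right multiplication by $\Gamma$.

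\medskip\noindent\textbf{Step 1: separation.}
By Borel density, the Lie algebra of the centralizer of $S$ is an ideal, and hence is zero. So some finite set $s_1,\ldots,s_k\in S$ has discrete centralizer. If $g,gu\in Z(H)$, then $u^{-1}s_iu\in\Gamma$ for all $i$. When $u$ is close to $1$, this forces $u^{-1}s_iu=s_i$ for all $i$, and then $u=1$. So there is $\delta>0$ such that every $Z(H)$ is $2\delta$-separated.

After shrinking $\delta$, no subgroup sufficiently close to $Y$ has a nontrivial element within $\delta$ of $1$. Otherwise, such elements or suitable powers of them would accumulate on a small nontrivial element of $\Gamma$.

Let $U$ be the open ball of radius $\delta/2$ about $1$, and let $H$ have law $\mu'$. Define a finite measure on $Y$ by
$$\nu(B)=\frac1{m(U)}\,\EE\,\#\{g\in Z(H)\cap U:\ g^{-1}Hg\in B\}.$$
If $H=g_0^{-1}H_0g_0$ with $H_0\in Y$, then $g_0^{-1}\Gamma\subset Z(H)$. Counting only these points and using the invariance of $\theta$, we get $\nu\geq t\theta/m(\Gamma\backslash G)$. By Lemma \ref{lem:face}, it suffices to show that $\iota^*\nu$ is a multiple of a co-sofic IRS.

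\medskip\noindent\textbf{Step 2: the finite sets.}
Write $\mu'=\lim\mu_n$, where $\mu_n=\sum_\Lambda c_{n,\Lambda}\mu_\Lambda$ is a finite convex combination. Realize $\mu_n$ as the law of $H_n=g_n^{-1}\Lambda g_n$, with $\Lambda$ chosen according to the weights and $\Lambda g_n$ uniform. Couple these so that $H_n\to H$ almost surely. After passing to a subsequence and applying Borel--Cantelli, we may assume that almost surely, for all large $n$,
\begin{equation}\label{eq:rate}
d(g^{-1}H_ng,\ g^{-1}Hg)\leq1/n\quad\text{whenever }d(1,g)\leq n.
\end{equation}

For each $\Lambda$ occurring in $\mu_n$, choose a maximal $\delta$-separated subset $A_{n,\Lambda}$ of
$$\{\Lambda g\in\Lambda\backslash G:\ d(g^{-1}\Lambda g,Y)\leq1/n\}.$$
For large $n$, Step 1 shows that its preimage in $G$ is $\delta$-separated. Since $\Lambda$ has finite covolume, $A_{n,\Lambda}$ is finite. Put $Z_n=\{g:\Lambda g_ng\in A_{n,\Lambda}\}$, which is invariant under left multiplication by $H_n$.

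Every accumulation point of the sets $Z_n$ lies in $Z(H)$, since $Y$ is closed. Conversely, by \eqref{eq:rate} and maximality, each $g\in Z(H)$ is within $\delta$ of a point of $Z_n$ for large $n$. Such points can accumulate only at $g$. So for large $n$ there is exactly one of them, say $g(n)$, and $g(n)\to g$. In any bounded set, all points of $Z_n$ are eventually of this form.

\medskip\noindent\textbf{Step 3: the actions.}
For a free generator $a$ of $F$ and $x,y\in A_{n,\Lambda}$, say that $x$ \emph{points to} $y$ if $d(x\iota(a),y)<\delta$. Set $x\cdot a=y$ if $x$ points only to $y$ and no other element points to $y$. Extend this partial bijection to a permutation. This makes $A_{n,\Lambda}$ into an $F$-set.

For $g\in Z(H)$, let $[g]_n=\Lambda g_ng(n)\in A_{n,\Lambda}$. The set $Z(H)$ is $2\delta$-separated and invariant under right multiplication by $\iota(a)$. So Step 2 gives $[g]_n\cdot a=[g\iota(a)]_n$ for large $n$. It follows that for each $w\in F$, we eventually have $[g]_n\cdot w=[g\iota(w)]_n$.

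We claim that for large $n$, the word $w$ fixes $[g]_n$ exactly when $\iota(w)\in g^{-1}Hg$. Write $g'=g\iota(w)$, so that $w$ fixes $[g]_n$ when $g'(n)g(n)^{-1}\in H_n$. If this holds infinitely often, then $g'g^{-1}\in H$. Conversely, if $g'g^{-1}\in H$, choose $h_n\in H_n$ converging to it. Then $h_ng(n)\in Z_n$ converges to $g'$, so it eventually equals $g'(n)$. This proves the claim.

\medskip\noindent\textbf{Step 4: counting.}
The intensity of $Z(H)$ is a multiple of $m$, so $Z(H)$ almost surely misses $\partial U$. Let $B\subset\Sub(F)$ be a set determined by finitely many words. By Step 3, almost surely
$$\#\{g\in Z_n\cap U:\ \Stab(\Lambda g_ng)\in B\}\ \longrightarrow\ \#\{g\in Z(H)\cap U:\ \iota^{-1}(g^{-1}Hg)\in B\}.$$
Both sides are at most $1$. Taking expectations and dividing by $m(U)$ gives
$$\sum_\Lambda\frac{c_{n,\Lambda}}{m(\Lambda\backslash G)}\,\#\{x\in A_{n,\Lambda}:\ \Stab x\in B\}\ \longrightarrow\ \iota^*\nu(B).$$
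So $\iota^*\nu$ is a limit of multiples of co-sofic IRSs, as required.
\end{proof}

The co-sofic IRSs form a closed convex set. So if an IRS is not co-sofic, then neither is a positive measure set of its ergodic components. We use this below to make our examples ergodic.

\subsection{The four exceptional surfaces}

\begin{theorem}\label{thm:four}
Let $\Sigma$ be the Loch Ness monster, the blooming Cantor tree, or the punctured version of either. There is an ergodic random surface that is almost surely homeomorphic to $\Sigma$ and is not co-sofic.
\end{theorem}

\begin{proof}
Take $F$ and $\theta_0$ as in Theorem \ref{thm:AL}, and let $k$ be the rank of $F$. Let $K$ have law $\theta_0$, and let $\mathcal G$ be its Schreier graph. Set $F'=F*\langle b,c\rangle$, and let $\pi:F'\to F$ be the retraction killing $b$ and $c$. We define two random subgroups $K'<F'$.
\begin{enumerate}
\item Let $K'=\pi^{-1}(K)\cap\ker(F'\to\ZZ^2)$, where the map kills $F$ and sends $b,c$ to a basis. The Schreier graph is the product of $\mathcal G$ with the square grid, so has one end.
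\item The Schreier graph of $\pi^{-1}(K)$ is $\mathcal G$ with two loops added at each vertex. Collapsing $\mathcal G$ to a point maps it onto a wedge of circles. Pull back the universal cover of this wedge, and let $K'$ be the corresponding subgroup. Its Schreier graph is a tree of copies of $\mathcal G$, in which all four $b$- and $c$-edges at each vertex are bridges leading to infinite branches. No end is isolated, so the ends form a Cantor set.
\end{enumerate}
Both constructions commute with moving the root, so $K'$ is an IRS of $F'$. In both cases $K'\cap F=K$.

Let $\Gamma\backslash\HH^2$ be a closed surface of genus $k+3$. Choose $k+2$ disjoint simple closed curves with connected complement. The dual graph is a rose, so we get a surjection $q:\Gamma\to F'$ with nontrivial kernel. Let $\iota:F\to\Gamma$ be a lift of the inclusion $F\to F'$, and let $\theta$ be the law of $q^{-1}(K')$. Then $\iota^*\theta=\theta_0$. By Proposition \ref{prop:decode}, the induced IRS $\mu$ is not co-sofic.

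The surface $q^{-1}(K')\backslash\HH^2$ is glued from copies of a compact genus one surface with boundary, one for each vertex of the Schreier graph of $K'$. So it has the same ends as that graph, and all of them are accumulated by genus. By the classification of surfaces \cite{Ric}, it is the Loch Ness monster in case 1 and the blooming Cantor tree in case 2.

For the punctured versions, we graft. Since $\mu_R\to\mu$ by Proposition \ref{prop:graft}, the IRS $\mu_R$ is not co-sofic when $R$ is large. Our surfaces have no cusps, so every neighborhood of an end has thick points arbitrarily far from its boundary. Hence $P_R$ accumulates at every end, and $X_R$ is the punctured version of $X$. Finally, pass to an ergodic component.
\end{proof}

\subsection{Groups of rank one}

We need the following from the theory of Dehn filling. A torsion-free, nonelementary hyperbolic group $\Gamma$ has a proper, hyperbolically embedded subgroup $E$ that is free of rank two, and any such subgroup is malnormal \cite{DGO}. By Sun's Cohen--Lyndon theorem \cite{Sun}, there is a finite subset of $E\setminus\{1\}$ with the following property. If $N\lhd E$ avoids this set and $M$ is the normal closure of $N$ in $\Gamma$, then
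\begin{equation}\label{eq:CL}
M=\mathop{\ast}_{t\in T}\ tNt^{-1}
\end{equation}
for some set $T$ of representatives of the left cosets of $EM$ in $\Gamma$. After conjugating by an element of $M$ and changing one representative, we may assume $1\in T$.

\begin{theorem}\label{thm:rankone}
Let $G$ be a connected, noncompact simple Lie group with trivial center. If $G$ has real rank at least two, every discrete IRS of $G$ is co-sofic. If $G$ has real rank one, then it has an ergodic, discrete, torsion-free IRS that is not co-sofic, and the co-sofic IRSs are nowhere dense among the discrete IRSs.
\end{theorem}

\begin{proof}
The higher rank statement is known. By \cite{SZ,7s}, an ergodic discrete IRS is either some $\mu_\Lambda$ or is concentrated on the trivial group. The latter is the limit along a chain of finite index normal subgroups of a cocompact lattice with trivial intersection.

Suppose $G$ has rank one, and let $\Gamma<G$ be a torsion-free cocompact lattice. It is a nonelementary hyperbolic group, so we may choose $E$ as above. Take $F$ and $\theta_0$ from Theorem \ref{thm:AL}. As $E$ is residually finite, there is a finite index $N\lhd E$ that satisfies \eqref{eq:CL} and has rank at least that of $F$. Fix a surjection $q:N\to F$ and a section $\iota:F\to N$.

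Let $K$ have law $\theta_0$, and let $e$ be independent and uniform in a set of representatives for $E/N$ containing $1$. The random subgroup $e\,q^{-1}(K)e^{-1}$ of $N$ has an $E$-invariant law. Take independent copies $K_t$ of it, indexed by $t\in T$. Let $p_t:M\to N$ be the homomorphism that sends $tnt^{-1}$ to $n$ and kills the other factors in \eqref{eq:CL}, and define
$$H=\bigcap_{t\in T}p_t^{-1}(K_t),\qquad S=\bigcap_{t\in T}\ker p_t\ \leq H.$$

We check that the law $\theta$ of $H$ is $\Gamma$-invariant. Fix $\gamma\in\Gamma$, and for $t\in T$ write $\gamma t=m_tt'e_t$ with $m_t\in M$, $t'\in T$ and $e_t\in E$. The map $t\mapsto t'$ is a bijection of $T$. Set $c_t=p_{t'}(m_t)e_t\in E$. Then
$$p_{t'}(\gamma x\gamma^{-1})=c_t\,p_t(x)\,c_t^{-1}\qquad\text{for all }x\in M.$$
Indeed, both sides are homomorphisms in $x$. They agree on $tNt^{-1}$, and both are trivial on the other factors. Hence
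$$\gamma H\gamma^{-1}=\bigcap_{t\in T}p_{t'}^{-1}\big(c_tK_tc_t^{-1}\big),$$
which has the same law as $H$. The same formula shows that $S$ is normal in $\Gamma$.

The set $T$ has at least two elements, since otherwise $N=M$ would be normal in $\Gamma$, contrary to the malnormality of $E$. So $S$ is nontrivial: it contains the commutator of any two elements from different factors.

Since $p_t$ kills $N$ for $t\neq1$, we have $H\cap N=K_1$. Considering the event $e=1$, we get $\iota^*\theta\geq\theta_0/[E:N]$. By Lemma \ref{lem:face}, $\iota^*\theta$ is not co-sofic. By Proposition \ref{prop:decode}, neither is the induced IRS $\mu$, and we may pass to an ergodic component.

Finally, if $\mu''$ is any discrete IRS, the same proposition shows that $(1-t)\mu''+t\mu$ is not co-sofic for $0<t\leq1$. These measures converge to $\mu''$ as $t\to0$. So the closed set of co-sofic IRSs has empty interior.
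\end{proof}

The projection $\SL_2(\RR)\to\PSL_2(\RR)$ is proper, so it induces a continuous map of Chabauty spaces that takes lattices to lattices. The preimages of our examples therefore answer Gelander's question for $\SL_2(\RR)$ as well.

\end{document}
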